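\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tC}{\widetilde C}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf Configuration spaces determine closed orientable\\ 3-manifolds}\\

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove that two closed orientable 3-manifolds are homeomorphic if and only if their spaces of pairs of distinct points are homotopy equivalent. The same holds for configurations of any fixed number $n\geq 2$ of points, ordered or unordered, and for graphical configuration spaces. For lens spaces, this settles a question that arose from the counterexample of Longoni and Salvatore to the homotopy invariance of configuration spaces. Our main invariant is a linear combination, modulo $p$, of two interior lattice points of a cographical zonotope. We extract it from an integral cohomology ring by a method of Crowley, Dorpalen-Barry, Henriques, and Proudfoot.
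\end{quote}}

\section{Introduction}
Let $M$ be a closed, connected, orientable 3-manifold, and let $\Gamma$ be a finite connected simple graph with vertex set $V$ and at least one edge. These assumptions are in force throughout. The {\bf graphical configuration space} $\Conf(\Gamma,M)$ is the space of maps $V\to M$ that take adjacent vertices to distinct points. For the complete graph $K_n$, it is the usual ordered configuration space $\Conf_n(M)$.

When $M=SU(2)$, Crowley, Dorpalen-Barry, Henriques, and Proudfoot \cite{CDHP} computed the integral cohomology ring of this space modulo translation. They used a circle action whose fixed components are indexed by the interior lattice points of a zonotope, and they realized the coordinates of those points as weights of equivariant line bundles. We will see that the same lattice points give homotopy invariants of the configuration spaces of other 3-manifolds, and that these invariants supply the information about $M$ that is missing from its homotopy type. Our main result is proved in Section \ref{sec:config}.

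\begin{theorem}\label{main}
Let $M$ and $M'$ be closed, connected, orientable 3-manifolds. The spaces $\Conf(\Gamma,M)$ and $\Conf(\Gamma,M')$ are homotopy equivalent if and only if $M$ and $M'$ are homeomorphic. In particular, the homotopy type of the complement of the diagonal in $M\times M$ is a complete invariant of $M$.
\end{theorem}

The homotopy equivalence is not assumed to respect the projections to $M$, the symmetries of $\Gamma$, or any structure near the diagonals.

\begin{corollary}\label{unordered}
For any $n\geq 2$, the unordered configuration spaces $\Conf_n(M)/S_n$ and $\Conf_n(M')/S_n$ are homotopy equivalent if and only if $M$ and $M'$ are homeomorphic.
\end{corollary}

\subsection{The homotopy invariance problem}
It was long asked whether the homotopy type of the configuration space of a closed manifold depends only on the homotopy type of the manifold. This is true after looping \cite{Levitt} and after enough suspensions \cite{AK}. For simply connected manifolds, it is true of the real homotopy type \cite{CW,Idrissi}. Longoni and Salvatore \cite{LS} showed that it is false in general. The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent, but Massey products distinguish the universal covers of their configuration spaces.

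Their example raised the opposite question, namely whether the homotopy type of $\Conf_2(L)$ determines a lens space $L$ up to homeomorphism. Miller \cite{Miller} constructed rational models for the universal covers of these spaces. Evans-Lee and Saveliev \cite{ELS} obtained partial answers from differential characters and Massey products. To our knowledge, the question had remained open. Theorem \ref{main} answers it, and it also treats connected sums, where one must recover each lens space summand together with its orientation.

\begin{remark}
Naef and Safronov \cite{NS} recover the Dennis trace of the simple homotopy type of a manifold from its framed configuration spaces of at most two points, together with their structure maps; see also \cite{Naef}. Our invariant modulo $p$ is similar in spirit, although we do not use their results. Turaev \cite{Turaev} and Kwasik and Schultz \cite{KS} showed that, given geometrization, simple homotopy equivalent closed orientable 3-manifolds are homeomorphic. Thus Theorem \ref{main} also says that, in dimension 3, the homotopy type of the configuration space carries exactly the simple homotopy type of the manifold.
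\end{remark}

\subsection{Lens spaces and lattice points}\label{sec:lens-intro}
Let $G=\Z/p$, where $p$ need not be prime, and let $\zeta=e^{2\pi\sqrt{-1}/p}$. Given units $a,b\in G^\times$, let $k\in G$ act on $S^3\subset\C^2$ by
$$k\cdot(x_1,x_2)=(\zeta^{ak}x_1,\zeta^{bk}x_2).$$
We write $L_{a,b}$ for the oriented quotient, and we call $a$ and $b$ its {\bf weights}. Swapping the weights, negating both, or multiplying both by a unit preserves the oriented homeomorphism type. Negating one of them reverses the orientation. We assume that $p\geq 5$ until Section \ref{sec:config}.

Let $\Delta_k:=\{(x,k\cdot x)\mid x\in S^3\}$. The universal cover of $\Conf_2(L_{a,b})$ is the {\bf orbit configuration space}
$$E=E_{a,b}:=(S^3\times S^3)\setminus\bigcup_{k\in G}\Delta_k.$$
The first projection makes $E$ a bundle over $S^3$, whose fiber $F=S^3\setminus G\cdot x$ is homotopy equivalent to a wedge of $p-1$ two-spheres. The {\bf meridian} $m_k$ is the class of the oriented boundary of a small ball around $k\cdot x$ in the fiber. The bundle has a section, so
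$$\pi_2(E)=H_2(E)=H:=\Z\{m_k\mid k\in G\}\Big/\Big\langle\sum_k m_k\Big\rangle.$$
Note that $H$ does not depend on the weights. Homology and cohomology are integral unless we say otherwise.

For distinct $i,j,k\in G$, let $o_a(i,j,k)$ be $1$ if $\zeta^{ai},\zeta^{aj},\zeta^{ak}$ are in counterclockwise order, and $0$ if they are not. Our invariant is the function
\begin{equation}\label{invariant}
c_{a,b}:=b\,o_a+a\,o_b,
\end{equation}
with values in $\Z/p$, taken up to an additive constant.

\begin{remark}
By \cite[Section 3.3]{CDHP}, the components of $\Conf_p(U(1))/U(1)$ correspond to the interior lattice points of the cographical zonotope in $H^1(K_p;\R)$. The configuration $k\mapsto\zeta^{ak}$ determines such a point $z_a$, and the numbers $o_a(i,j,k)$ are affine coordinates of $z_a$. Thus \eqref{invariant} records $bz_a+az_b$ modulo $p$. It is essential here that the method of \cite{CDHP} works over the integers.
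\end{remark}

The following proposition, proved in Section \ref{sec:ec}, says that this invariant can be read off from a part of the lens space. This is what will allow us to handle connected sums.

\begin{proposition}\label{rigidity}
Let $U\subset S^3$ be a nonempty, simply connected open set that is invariant under the action with weights $a,b$, and let $E_U:=E_{a,b}\cap(U\times U)$. Let $\mu\in G^\times$. Suppose that $\psi:E_U\to E_{a',b'}$ is a continuous map with the following properties:
\begin{itemize}
\item For the diagonal actions of $G$, we have $\psi(k\cdot z)=(\mu k)\cdot\psi(z)$.
\item The map $\psi_*:H_2(E_U)\to H$ is the one induced by the inclusion $E_U\subset E_{a,b}$.
\end{itemize}
Then $L_{a,b}$ and $L_{a',b'}$ are homeomorphic. If moreover $\mu=1$ and $ab=a'b'$, then there is an orientation preserving homeomorphism between them.
\end{proposition}

To apply Proposition \ref{rigidity}, we must know that a homotopy equivalence preserves meridians. For connected sums, this will follow from the module structure of $\pi_2$. For lens spaces it does not, because the module $H$ typically has infinitely many automorphisms. We use Whitehead products instead. The {\bf degree} of a class in $\pi_3(E)$ is its image in $\pi_3(S^3)=\Z$ under the first projection. The next result is proved in Section \ref{sec:whitehead}.

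\begin{proposition}\label{meridians}
For every $k\in G$, there is a class $s_k\in\pi_3(E_{a,b})$ of degree $1$ with $[s_k,m_k]=0$. Conversely, suppose that $a\neq\pm b$, that $m\in H$, and that $[s,m]=0$ for some $s\in\pi_3(E_{a,b})$ of nonzero degree. Then $m$ is a multiple of a meridian.
\end{proposition}

\begin{example}
Let $p=11$. The three lens spaces $L_{1,1}$, $L_{1,2}$, and $L_{1,3}$ are homotopy equivalent. The function \eqref{invariant} takes the values
$$\{0,2\},\qquad\{0,1,2,3\},\qquad\text{and}\qquad\{0,1,3,4\},$$
respectively. No two of these sets are related by an affine transformation of $\Z/11$, since the second is an arithmetic progression and the third is not. The proof of Proposition \ref{rigidity} shows that this is what separates the three configuration spaces.
\end{example}

\section{Orbit configuration spaces}
This section contains the proofs of Propositions \ref{rigidity} and \ref{meridians}.

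\subsection{Cyclic orders}\label{sec:orders}
The function $o_a$ is invariant under translations of $G$ and under cyclic permutations of its arguments, and a transposition replaces it by $1-o_a$. For distinct $i,j,k,l$, it satisfies
\begin{equation}\label{cocycle}
o_a(j,k,l)-o_a(i,k,l)+o_a(i,j,l)-o_a(i,j,k)=0.
\end{equation}
We call the corresponding cyclic order on $G$ the {\bf $a$-order}. The neighbors of $0$ in this order are $\pm a^{-1}$, so
\begin{equation}\label{same-order}
o_a\in\{o_b,1-o_b\}\iff a=\pm b.
\end{equation}
For distinct $i,j,k$, put $T_{ijk}:=|o_a(i,j,k)-o_b(i,j,k)|$, and put $T_{ijk}:=0$ if two indices coincide. The function $T$ is symmetric and translation invariant. By \eqref{cocycle}, it takes the value $1$ on an even number of the triples in any four-element set.

We call $S\subset G$ a {\bf split} if $T_{ijk}=T_{ijl}$ for all $i,j\in S$ and $k,l\notin S$. The parity condition shows that the complement of a split is a split. If $S$ and $S'$ are splits and $S\cup S'\neq G$, then $S\cap S'$ is a split. Indeed, for $i,j\in S\cap S'$, the function $k\mapsto T_{ijk}$ is constant on each of the overlapping sets $G\setminus S$ and $G\setminus S'$.

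\begin{lemma}\label{no-splits}
If $a\neq\pm b$, there is no split $S$ with $2\leq|S|\leq p-2$.
\end{lemma}

\begin{proof}
Suppose that there is one, and choose it as small as possible, so that $|S|\leq p/2$. If a translate $S'\neq S$ meets $S$, then neither $S\cup S'$ nor $S\cup(G\setminus S')$ is all of $G$. Hence $S\cap S'$ and $S\setminus S'$ are splits, and minimality forces $|S|=2$. If there is no such translate, then $S$ is a coset of a subgroup.

We claim that, in either case, some set $J$ with $2\leq|J|\leq p-2$ is an interval for both the $a$-order and the $b$-order. For distinct $i,j\in S$, the split condition says that the chord joining $i$ to $j$ divides $G\setminus S$ into the same two parts in both orders. If $|S|=2$, let $J$ be the union of $S$ and the smaller part; it has at most $\lfloor p/2\rfloor+1\leq p-2$ elements. Now suppose that $S$ is a coset of index $d\geq 2$ with $|S|\geq 3$. In both orders, each gap between consecutive elements of $S$ contains $d-1$ elements. Choose $i,j\in S$ consecutive in the $a$-order. One of the two parts then has $d-1$ elements, so it is a single gap in the $b$-order as well. Let $J$ be the union of this part with $\{i,j\}$.

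After relabeling $G$, we may assume that $a=1$. After taking a complement and translating, we may assume that $J=\{0,\ldots,r-1\}$ with $2\leq r\leq p/2$. Write $\pm b^{-1}$ as an integer $h$ with $2\leq h\leq p/2$. Since $J$ is an interval for the $b$-order, $J\setminus(J+h)$ has one element. But $J+h\subset\{2,\ldots,p-1\}$ omits both $0$ and $1$, which is a contradiction.
\end{proof}

\subsection{Equivariant cohomology}\label{sec:ec}
The torus $\T:=U(1)^2$ acts on $S^3$, and the action of $G$ factors through the homomorphism $\gamma(k):=(\zeta^{ak},\zeta^{bk})$. Let $\T$ act diagonally on $S^3\times S^3$. For $i\neq j$, it preserves
$$E_{ij}:=(S^3\times S^3)\setminus(\Delta_i\cup\Delta_j),$$
which is a bundle over $S^3$ whose fiber is homotopy equivalent to $S^2$. For any free $G$-space $Z$, let $t\in H^2(Z/G)$ be the Chern class associated with the character $k\mapsto\zeta^k$. If $Z$ is simply connected, then $t$ has order $p$, and it generates the kernel of $H^2(Z/G)\to H^2(Z)$.

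The proof of the next lemma adapts the computation of weights in \cite[Section 3.4]{CDHP}.

\begin{lemma}\label{weights}
There is a sign $\epsilon$, independent of all choices, with the following property. For any $i\neq j$, there is a class $\alpha\in H^2(E_{ij}/G)$ that takes the value $1$ on $m_i$, and whose restriction to $\Delta_k/G\cong L_{a,b}$ is $\epsilon\, c_{a,b}(i,j,k)\,t$ for all $k\neq i,j$.
\end{lemma}

\begin{proof}
Since $E_{ij}$ is simply connected and $H^3(B\T)=0$, the generator of $H^2(E_{ij})$ that takes the value $1$ on $m_i$ lifts to a class $\bar\alpha\in H^2_\T(E_{ij})$. The restriction of $\bar\alpha$ to $\Delta_k$ is an element
$$n_1(k)\,t_1+n_2(k)\,t_2\;\in\; H^2_\T(S^3)=\Z t_1\oplus\Z t_2,$$
where $t_1$ and $t_2$ are the standard characters of $\T$.

The circle $\T_2:=1\times U(1)$ fixes $x=(1,0)$, and $n_2(k)$ is the $\T_2$-weight of $\bar\alpha$ at the point $(x,k\cdot x)$. The fixed locus of $\T_2$ in the fiber of $E_{ij}$ over $x$ is $U(1)\setminus\{\zeta^{ai},\zeta^{aj}\}$. This is a union of two arcs, and $o_a(i,j,k)$ records which of them contains $k\cdot x$. A small sphere around $i\cdot x$ is rotated by $\T_2$ in the standard way, with one pole in each arc, and $\bar\alpha$ has degree $1$ on it. The weights at the two poles therefore differ by $\pm 1$. Thus $n_2(k)-\epsilon\,o_a(i,j,k)$ is independent of $k$, where the sign $\epsilon$ depends only on orientation conventions.

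Exchanging the two coordinates of $\C^2$ preserves the orientation of $S^3$, so $n_1(k)-\epsilon\,o_b(i,j,k)$ is also independent of $k$, with the same sign. After adding a character of $\T$ to $\bar\alpha$, we may assume that both constants are zero. Let $\alpha$ be the restriction of $\bar\alpha$ along $\gamma$, which takes $t_1$ to $at$ and $t_2$ to $bt$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigidity}]
Put $Y:=E_U/G$ and $Y':=E_{a',b'}/G$, and write $c:=c_{a,b}$ and $c':=c_{a',b'}$. The map $\psi$ descends to a map $Y\to Y'$ with $\psi^*t=\mu t$.

We begin with two observations. First, $Y'$ is a bundle over $L_{a',b'}$ with fiber $F$. The fundamental group of the base acts trivially on $H^*(F)$, and there is a section, given by $x\mapsto(x,\lambda x)$ for a scalar $\lambda\neq1$ in $U(1)$ close to $1$. The only possible differential $H^2(F)\to H^3(L_{a',b'})$ in the Serre spectral sequence therefore vanishes, and the Leray--Hirsch theorem gives
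\begin{equation}\label{LH}
H^4(Y')=t\cdot H^2(Y').
\end{equation}
Second, integration over the normal spheres of $(\Delta_k\cap (U\times U))/G\cong U/G$ defines a map $\res_k:H^4(Y)\to H^2(U/G)$. If $\alpha,\beta\in H^2(Y)$ and $\alpha$ extends across this submanifold, then
\begin{equation}\label{residue}
\res_k(\alpha\beta)=\beta(m_k)\cdot\alpha|_{\Delta_k}.
\end{equation}
The same applies to $Y'$.

Fix $i\neq j$, and let $\alpha\in H^2(Y)$ and $\alpha'\in H^2(Y')$ be the restrictions of the classes in Lemma \ref{weights}. They come from the same linear functional on $H$. By our hypothesis on $\psi_*$, the classes $\psi^*\alpha'$ and $\alpha$ agree on the simply connected space $E_U$, so
$$\psi^*\alpha'=\alpha+\kappa t$$
for some $\kappa\in\Z/p$. Let $k\neq i,j$, and choose $\beta\in H^2(Y')$ with $\beta(m_k)=1$. By \eqref{LH}, we can write $\alpha'\beta=t\xi$, and \eqref{residue} gives $\xi(m_k)\equiv\epsilon\, c'(i,j,k)$ modulo $p$. Pulling back to $Y$, we obtain
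$$(\alpha+\kappa t)\,\psi^*\beta=\mu t\,\psi^*\xi.$$
Now apply $\res_k$. Since $\psi_*m_k=m_k$ and $t$ has order $p$ in $H^2(U/G)$, we find that
$$\epsilon\, c(i,j,k)+\kappa=\epsilon\mu\, c'(i,j,k).$$
Thus $c-\mu c'$ does not depend on its third argument. It is invariant under cyclic permutations, and any two ordered triples are connected by changing one entry at a time. Hence $c-\mu c'$ is constant.

Suppose that $a\neq\pm b$. By \eqref{same-order}, the pair $(o_a,o_b)$ takes all four possible values, so $c$ takes the four distinct values $0,a,b,a+b$. Transposing two arguments pairs $0$ with $a+b$ and $a$ with $b$, and the differences between distinct unpaired values are $\pm a$ and $\pm b$. If instead $a=\pm b$, then $c$ takes exactly two values, and its level sets are those of $o_a$. The same analysis applies to $c'$, so there are two possibilities:
\begin{itemize}
\item We have $a\neq\pm b$, $a'\neq\pm b'$, and $\{\pm a,\pm b\}=\{\pm\mu a',\pm\mu b'\}$.
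\item We have $a=\pm b$, $a'=\pm b'$, and, by \eqref{same-order}, $a'=\pm a$.
\end{itemize}
In both cases the lens spaces are homeomorphic. If $\mu=1$, then after possibly swapping the weights we have $a'=\pm a$ and $b'=\pm b$. If also $ab=a'b'$, then the two signs agree, and the oriented lens spaces are homeomorphic.
\end{proof}

\subsection{Whitehead products}\label{sec:whitehead}
The dual of $H_\Q$ is the vector space $I:=\{x\in\Q^G\mid\sum_k x_k=0\}$, and the meridian $m_k$ is the coordinate function $x_k$ on $I$. By the Hilton--Milnor theorem, the rational homotopy Lie algebra of $F$ is free on $H_\Q$, placed in odd degree. We will use two consequences of this:
\begin{itemize}
\item The rule $[m,m']\mapsto mm'$ identifies $\pi_3(F)_\Q$ with the space of quadratic forms on $I$.
\item For quadratic forms $R_k$, we have $\sum_k[R_k,m_k]=0$ in $\pi_4(F)_\Q$ if and only if the differential form $\sum_k R_k\,dx_k$ is closed on $I$.
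\end{itemize}
The second holds because the relations are spanned by the Jacobi identities, which correspond to the forms $d(mm'm'')$. Since $E\to S^3$ has a section, $\pi_*(F)$ injects into $\pi_*(E)$.

For $\tau\in\T$, let $s_\tau(x):=(x,\tau x)$. Fix a small $\delta>0$, and let $s_k:S^3\to E$ be the section $s_\tau$ with $\tau=e^{\sqrt{-1}\delta}\gamma(k)$. The difference $s_k-s_l$ has degree zero, so it lies in $\pi_3(F)$. Consider the quadratic forms
$$Q_k(x):=-\sum_{\{i,j\}\subset G}T_{ijk}\,x_ix_j.$$

\begin{lemma}\label{hopf}
There is a constant $\rho=\pm\frac12$ such that $s_k-s_l=\rho\,(Q_k-Q_l)$ for all $k,l\in G$.
\end{lemma}

\begin{proof}
Let $e_i$ denote the standard basis vectors of $\Q^G$. A quadratic form on $I$ is determined by its values on the vectors $e_i-e_j$, and $Q_k(e_i-e_j)=T_{ijk}$. Evaluation at $e_i-e_j$ is the map on $\pi_3$ induced by the inclusion of $F$ into the fiber of $E_{ij}$. We may therefore compare the sections in $E_{ij}$.

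The section $s_\tau$ lands in $E_{ij}$ when each coordinate of $\tau$ differs from the corresponding coordinates of $\gamma(i)$ and $\gamma(j)$. Move $\gamma(i)$ to $(1,1)$ and $\gamma(j)$ to $(-1,-1)$ by an isotopy of each factor of $\T$. This deforms $E_{ij}$, through bundles over $S^3$, to the space $\{(x,y)\mid y\neq\pm x\}$. It deforms $s_k$ to a section homotopic to $s_\tau$ with $\tau=(\pm\sqrt{-1},\pm\sqrt{-1})$, where the two signs agree exactly when $T_{ijk}=0$. This includes the case $k\in\{i,j\}$, because both coordinates of $\gamma(k)$ were perturbed in the same direction.

Identify $S^3$ with the unit quaternions by writing $x=x_1+x_2\mathbf j$. Trivialize the deformed bundle by the map $(x,y)\mapsto yx^{-1}\in S^3\setminus\{\pm1\}\simeq S^2$. If the signs agree, then $\tau x=\pm\mathbf ix$, and the section becomes constant. If they disagree, then $\tau x=\pm x\mathbf i$, and the section becomes $x\mapsto\pm x\mathbf ix^{-1}$. Since the antipodal map acts trivially on $\pi_3(S^2)$, both signs give the same Hopf class $\eta$. Thus $s_k-s_l$ maps to $(T_{ijk}-T_{ijl})\,\eta$. The lemma follows, because $\eta$ is $\pm\frac12$ times the Whitehead square of either generator of $\pi_2(S^2)$.
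\end{proof}

\begin{proof}[Proof of Proposition \ref{meridians}]
Let $S^2$ be the sphere of unit imaginary quaternions. The map
$$S^3\times S^2\to E,\qquad (x,w)\mapsto\big(x,\,e^{\delta w}(k\cdot x)\big)$$
restricts to $s_k$ on $S^3\times\{\mathbf i\}$ and to $\pm m_k$ on the second factor. Hence $[s_k,m_k]=0$.

Now suppose that $a\neq\pm b$ and $[s,m]=0$, and write $m=\sum_k u_km_k$. Working rationally, we may assume that $s$ has degree $1$. By Lemma \ref{hopf}, there is a quadratic form $Q$ such that $s-s_k=\rho\,(Q-Q_k)$ for all $k$. Since $\sum_k u_k[s-s_k,m_k]=0$, the form $\sum_ku_k(Q-Q_k)\,dx_k$ is closed on $I$. That is,
$$dQ\wedge dm=\sum_ku_k\,dQ_k\wedge dx_k.$$
Evaluate this identity at a point $x\in I$ on two vectors $v,w\in I$ that are annihilated by $m$. We obtain $\sum_lN(l)\,x_l=0$, where
$$N(l):=\sum_{\{j,k\}\subset G}T_{jkl}\,(u_k-u_j)(v_jw_k-v_kw_j).$$
Since this holds for all $x\in I$, the number $N(l)$ is independent of $l$.

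Take four distinct elements of $G$, which we label $1,2,3,4$ for brevity. We claim that
\begin{equation}\label{rule}
T_{123}=T_{124}\neq T_{134}=T_{234}\quad\Longrightarrow\quad u_1=u_2\ \text{ or }\ u_3=u_4.
\end{equation}
Suppose that $u_1\neq u_2$. The vectors in $I$ that are supported on these four elements and annihilated by $m$ form a plane. It has a basis $v,w$ whose Pl\"ucker coordinates, in the order $12,13,14,23,24,34$, are
$$u_4-u_3,\quad u_2-u_4,\quad u_3-u_2,\quad u_4-u_1,\quad u_1-u_3,\quad u_2-u_1.$$
For this choice,
$$N(l)=A\,(T_{12l}+T_{34l})+B\,(T_{13l}+T_{24l})+C\,(T_{14l}+T_{23l}),$$
where
$$A=(u_2-u_1)(u_4-u_3),\qquad B=(u_3-u_1)(u_2-u_4),\qquad C=(u_4-u_1)(u_3-u_2).$$
We have $A+B+C=0$. Under the hypothesis of \eqref{rule}, it follows that $N(1)=A\,(T_{134}-T_{123})=-N(3)$. Since $N(1)=N(3)$, we conclude that $A=0$, which proves the claim.

By \eqref{same-order}, $T$ is not constant on triples of distinct elements, so it is not constant on the triples of some four-element set. By parity, that set can be labeled so as to satisfy the hypothesis of \eqref{rule}. Thus the function $k\mapsto u_k$ has a level set $S$ with $|S|\geq2$.

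This level set is a split. Indeed, let $i,j\in S$ and $k,l\notin S$, and suppose that $T_{ijk}\neq T_{ijl}$. By parity, the hypothesis of \eqref{rule} holds either for the two pairs $\{i,k\},\{j,l\}$ or for the two pairs $\{i,l\},\{j,k\}$, and the conclusion fails in both cases. Lemma \ref{no-splits} now gives $|S|\geq p-1$. Since the meridians sum to zero, $m$ is a multiple of one of them.
\end{proof}

\section{Graphical configuration spaces}\label{sec:config}
We now prove Theorem \ref{main}; only one implication requires an argument. Orient $M$ and $M'$, let $\pi$ and $\pi'$ be their fundamental groups, and put $n:=|V|$. We will use geometrization freely, and in particular the following consequence of it \cite[Section 2.1]{AFW}.

\begin{theorem}\label{geometrization}
Let $N$ and $N'$ be closed, orientable, prime 3-manifolds with isomorphic fundamental groups. If the group is not finite cyclic, then $N$ and $N'$ are homeomorphic. If they are aspherical, then every isomorphism of fundamental groups is induced by a homeomorphism.
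\end{theorem}

\subsection{Homology groups}\label{sec:groups}
Since the diagonals have codimension 3, the fundamental group of $\Conf(\Gamma,M)$ is $\pi^V$. Its universal cover $\tC$ is the complement in $\tM^V$ of the submanifolds
$$\Delta_{e,g}:=\{x\in\tM^V\mid x_v=g\,x_u\},$$
where $g\in\pi$ and $e=(u,v)$ ranges over the edges, each given an orientation. These submanifolds are simply connected and locally finite, and they meet each other in codimension at least 6. By the Thom isomorphism, the homology of the pair $(\tM^V,\tC)$ vanishes in degrees $2$ and $4$, and in degree 3 it is free on the $\Delta_{e,g}$. We obtain an exact sequence of $\pi^V$-modules
\begin{equation}\label{gysin}
0\to H_3(\tC)\to H_3(\tM^V)\to\bigoplus_e\Z[\pi]\to H_2(\tC)\to H_2(\tM)^V\to0.
\end{equation}
The images $m_{e,g}\in H_2(\tC)$ of the basis elements are again called {\bf meridians}. An element $h\in\pi^V$ takes $m_{e,g}$ to $m_{e,h_vgh_u^{-1}}$, so the stabilizer of the basis element $(e,g)$ is
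$$D_{e,g}:=\{h\in\pi^V\mid h_v=gh_ug^{-1}\}\cong\pi^{n-1}.$$

Write $\tC_2$ for the universal cover of $\Conf_2(M)$. Each edge $e=(u,v)$ gives a projection $\pr_e:\tC\to\tC_2$. It has a section $\sigma_e$, which sends $(x,y)$ to the configuration with $u$ at $x$, with $v$ at $y$, and with the other vertices at distinct points very close to $x$, in the direction of a nowhere vanishing vector field on $M$.

Fix a homotopy equivalence from $\Conf(\Gamma,M)$ to $\Conf(\Gamma,M')$. It lifts to a homotopy equivalence $f:\tC\to\tC'$ that is equivariant with respect to an isomorphism $\phi:\pi^V\to(\pi')^V$. For edges $e$ and $e'$, we will consider the composite
\begin{equation}\label{psi}
\psi:=\pr_{e'}\circ f\circ\sigma_e:\tC_2\to\tC_2'.
\end{equation}

\subsection{The case of a finite fundamental group}
Suppose that $\pi$ is finite. Then $\pi\cong\pi'$ by the Krull--Schmidt theorem. If this group is not cyclic, we are done by Theorem \ref{geometrization}. Otherwise $M=L_{a,b}$ and $M'=L_{a',b'}$ for the same group $G=\Z/p$. If $a=\pm b$ and $a'=\pm b'$, they are homeomorphic. By symmetry, we may therefore assume that $a'\neq\pm b'$, which implies that $p\geq5$.

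In \eqref{gysin}, the class of the factor $S^3$ indexed by a vertex $w$ maps to the signed sum, over the edges at $w$, of the norm elements of $\Z[G]$. The signs are those of the incidence matrix of $\Gamma$. Since $\Gamma$ is connected, $H_3(\tC)$ is infinite cyclic, generated by a class that has degree $1$ in every coordinate. The same is true of $\tC'$. Thus, for any $e$ and $e'$, the map \eqref{psi} takes $s_0$ to a class of degree $\pm1$.

The sequence \eqref{gysin} also shows that the maps $\pr_e$ identify the quotient of $H_2(\tC)$ by its $G^V$-invariants with a sum $\bigoplus_eH_e$ of copies of $H$. The characters that occur in $H_e\otimes\C$ are the nontrivial powers of the character $h\mapsto\zeta^{h_v-h_u}$, which has order $p$. No character occurs for two different edges. It follows that $f_*$ carries each $H_e$ isomorphically onto a single summand $H_{e'}$. Fix such a pair of edges. Then $\psi:E_{a,b}\to E_{a',b'}$ induces an automorphism of $H$.

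By Proposition \ref{meridians}, $\psi_*m_0$ is a multiple of a meridian, and the coefficient is $\pm1$ because $\psi_*$ is an automorphism. After composing with a deck transformation and possibly reversing the orientation of $M'$, we have $\psi_*m_0=m_0$. The map $\psi$ is equivariant with respect to an endomorphism of $G\times G$, so $\psi_*m_k=m_{\nu k}$ for some $\nu\in G$, which must be a unit. After relabeling the group of $M'$, we may assume that $\nu=1$.

Finally, the diagonal subgroup of $G^V$ is the kernel of the action on $\bigoplus_eH_e$, so $\phi$ preserves it and acts on it by a unit $\mu$. Hence $\psi$ satisfies the hypotheses of Proposition \ref{rigidity} with $U=S^3$, and $M$ is homeomorphic to $M'$.

\subsection{Recovering an infinite fundamental group}
From now on $\pi$ is infinite, and hence so is $\pi'$. Note that $\pi$ has trivial center if and only if $\pi'$ does.

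\begin{lemma}\label{centerless}
If $\pi$ has trivial center, then $\phi$ carries each factor of $\pi^V$ onto a factor of $(\pi')^V$.
\end{lemma}

\begin{proof}
By a theorem of Epstein \cite{Epstein}, if an infinite 3-manifold group is a nontrivial direct product, then one factor is infinite cyclic. Thus $\pi$ and $\pi'$ are directly indecomposable. Let $A$ be the image of one factor of $\pi^V$, and let $B$ be the image of the product of the others. Then $A$ is the centralizer of $B$, and a centralizer in $(\pi')^V$ is the product of its intersections with the factors. Hence $A$ lies in a single factor. The $n$ subgroups obtained in this way generate $(\pi')^V$, so they are exactly the $n$ factors.
\end{proof}

\begin{lemma}\label{center}
If $\pi$ has nontrivial center, then $\pi\cong\pi'$.
\end{lemma}

\begin{proof}
Both manifolds are prime and Seifert fibered \cite{AFW}. If $\pi$ is virtually abelian, then so is $\pi'$, and each manifold is either $S^1\times S^2$ or flat. The six orientable flat manifolds have distinct first homology groups \cite[Section 3.5]{Wolf}, and $H_1(M)^n$ determines $H_1(M)$. Moreover, $\pi^n\cong\Z^n$ only for $S^1\times S^2$. This settles the virtually abelian case.

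Otherwise both manifolds are aspherical, with geometry $\mathbb H^2\times\R$, $\widetilde{SL}_2$, or Nil \cite{Scott}. For these geometries, an element that centralizes a subgroup of finite index lies in the infinite cyclic normal subgroup generated by a regular fiber. Since the centers are nontrivial, the fiber subgroups are equal to the centers $Z$ and $Z'$.

By \eqref{gysin}, the meridians form a basis of $H_2(\tC')$. The group $S:=\phi(D_{e,g})$ fixes the nonzero class $f_*m_{e,g}$, so it has a finite orbit on this basis. Thus some normal subgroup $S_0\subset S$ of finite index lies in a stabilizer $D'_{e',x}$, where $e'=(u',v')$. Both $S_0$ and $D'_{e',x}$ are fundamental groups of closed orientable aspherical manifolds of dimension $3(n-1)$, so $S_0$ has finite index in $D'_{e',x}$.

We claim that $S\subset D'_{e',x}$. After conjugating, we may assume that $x=1$. Any $h\in S$ normalizes $S_0$, so $h_{v'}^{-1}h_{u'}$ centralizes a subgroup of finite index in $\pi'$, and therefore lies in $Z'$. The map $h\mapsto h_{v'}^{-1}h_{u'}$ is then a homomorphism from $S$ to $Z'\cong\Z$ that vanishes on $S_0$. It must be trivial, which proves the claim.

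The same argument applies to $\phi^{-1}$, and none of the subgroups $D_{e,g}$ properly contains another. Hence $\phi(D_{e,g})=D'_{e',x}$. Now let $D\cong\pi$ be the intersection of the groups $D_{e,1}$ over the $n-1$ edges of a spanning tree. It meets the center $Z^V$ in a group of rank one. Its image $\phi(D)$ is an intersection of $n-1$ groups $D'_{e',x}$. The rank of $\phi(D)\cap(Z')^V$ is the number of components of the graph on $V$ formed by these edges $e'$. They therefore form a spanning tree, which implies that $\phi(D)\cong\pi'$.
\end{proof}

In all cases $\pi\cong\pi'$. If $M$ is prime, then so is $M'$, and Theorem \ref{geometrization} completes the proof. If $\pi\cong\Z/2*\Z/2$, then both manifolds are $\R P^3\#\R P^3$.

\subsection{The case of a connected sum}
It remains to treat the case where $\pi$ is a nontrivial free product other than $\Z/2*\Z/2$. Such a group has infinitely many ends, it acts minimally on its space of ends, and each of its nontrivial conjugacy classes is infinite.

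The module $P:=H_2(\tM)\cong H^1(\pi;\Z[\pi])$ is the group of continuous integer valued functions on the space of ends, modulo constants. It is nonzero and torsion-free. It has no nonzero invariants, since a bounded function that is invariant up to constants is invariant, and is then constant by minimality. By the K\"unneth theorem, $H_3(\tM^V)=0$, so \eqref{gysin} becomes
$$0\to\bigoplus_e\Z[\pi]\to H_2(\tC)\to P^V\to0.$$
We write $m_g$ for the meridians of $\tC_2$.

\begin{lemma}\label{normalize}
There exist an identification of $\pi'$ with $\pi$, an orientation of $M'$, and a $(\pi\times\pi)$-equivariant map $\psi:\tC_2\to\tC_2'$ such that $\psi_*m_g=m_g$ for all $g\in\pi$.
\end{lemma}

\begin{proof}
By Lemma \ref{centerless}, $\phi$ is given by a permutation $w\mapsto w'$ of $V$ and isomorphisms $\phi_w:\pi\to\pi'$. Let $e=(u,v)$. The class $f_*m_{e,1}$ is fixed by the group $\phi(D_{e,1})$, which surjects onto every factor of $(\pi')^V$. Its image in $(P')^V$ therefore vanishes, so it is a linear combination of meridians, each of which has a finite orbit under $\phi(D_{e,1})$.

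This group acts transitively on the meridians of any edge other than $e':=(u',v')$. So $e'$ must be an edge, and its meridians are permuted by the rule $x\mapsto\phi_v(g)\,x\,\phi_u(g)^{-1}$. If $x$ and $y$ both have finite orbits, then $y^{-1}x$ has a finite conjugacy class, so $x=y$. Thus $f_*$ takes each meridian to a multiple of a meridian. The same is true of its inverse, so the coefficients are $\pm1$.

Fix $e$. After composing $f$ with a deck transformation and choosing the orientation of $M'$, we have $f_*m_{e,1}=m_{e',1}$. Comparing stabilizers gives $\phi_u=\phi_v$, and we use this isomorphism to identify $\pi$ with $\pi'$. The map \eqref{psi} is then equivariant. The class $(\sigma_e)_*m_1$ maps to zero in $P^V$, so it is $m_{e,1}$ plus a combination of meridians of other edges. The map $f_*$ takes these other meridians to meridians of edges other than $e'$, and those are killed by $\pr_{e'}$. Hence $\psi_*m_1=m_1$, and the lemma follows by equivariance.
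\end{proof}

We call a class in $H_2(\tC_2)$ {\bf vertical} if it is killed by the first projection to $\tM$, and {\bf horizontal} if it is killed by the second. The first projection is a fibration and $H_2=\pi_2$, so every vertical class has the form $S=\{x\}\times S_0$, where $S_0$ is a 2-cycle in $\tM\setminus\pi x$. The analogous statement holds for horizontal classes, and the two kinds of classes together span $H_2(\tC_2)$. A class is vertical if and only if it is fixed by $\pi\times1$ modulo the span of the meridians. Thus $\psi_*$ preserves vertical classes, and likewise horizontal ones.

For a vertical class $S$ and an element $g\in\pi$, let $\lambda_S(g)$ be the intersection number of $S_0$ with a path $\ell$ from $x$ to $gx$. The chain $\ell\times S_0$ in $\tM\times\tM$ has boundary $(g,1)S-S$. This class is therefore a combination of meridians, in which the coefficient of $m_1$ is $\lambda_S(g)$, up to a universal sign. Lemma \ref{normalize} now gives
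\begin{equation}\label{lambda}
\lambda_{\psi_*S}=\lambda_S.
\end{equation}
We define $\lambda_S$ for horizontal classes in the same way, and \eqref{lambda} holds for them as well.

\begin{lemma}\label{degree}
The fundamental classes of $M$ and $M'$ have the same image in $H_3(\pi)$.
\end{lemma}

\begin{proof}
Let $h:M\to M'$ be the composite of three maps: the section $M\to\Conf_2(M)$ given by a nowhere vanishing vector field, the map induced by $\psi$, and the second projection. It induces the identity on $\pi$. Since $\psi_*$ preserves horizontal classes, $h_*:P\to P'$ takes the second projection of any class $S$ to the second projection of $\psi_*S$.

Let $\mathrm{PD}:H^1(\pi;\Z[\pi])\to P$ and $\mathrm{PD}':H^1(\pi;\Z[\pi])\to P'$ be the Poincar\'e duality isomorphisms of $M$ and $M'$. For a vertical class $S$, the cocycle dual to $S_0$ records its intersection numbers with paths between points of the orbit $\pi x$, so it is determined by $\lambda_S$. Every element of $P$ is represented by some $S_0$, so \eqref{lambda} gives $h_*\circ\mathrm{PD}=\mathrm{PD}'$. On the other hand, naturality of the cap product gives $h_*\circ\mathrm{PD}=\deg(h)\,\mathrm{PD}'$. Since $P'$ is nonzero and torsion-free, $h$ has degree $1$.
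\end{proof}

By the uniqueness of free product decompositions, $M$ and $M'$ have the same number of summands $S^1\times S^2$. Their other prime summands are matched in pairs $N,N'$ whose fundamental groups are conjugate in $\pi$. The group $H_3(\pi)$ is the direct sum of the groups $H_3(\pi_1N)$, so Lemma \ref{degree} says that each resulting isomorphism $\pi_1N\cong\pi_1N'$ preserves the fundamental class.

\begin{lemma}\label{lens-summand}
If $N$ is a lens space, then there is an orientation preserving homeomorphism from $N$ to $N'$.
\end{lemma}

\begin{proof}
Let $G=\Z/p$ be the subgroup $\pi_1N\subset\pi$. It stabilizes a component $U\subset\tM$ of the preimage of the open punctured summand. We identify $U$, preserving orientation, with the complement of a $G$-orbit of closed balls in $S^3$, and we let $a,b$ be the weights of the action. Define $U'\subset\tM'$ and $a',b'$ in the same way, using the same subgroup $G$. The class of $L_{a,b}$ in $H_3(G)$ is $(ab)^{-1}$ times that of $L_{1,1}$, so $ab=a'b'$. For $p\leq4$, all units are $\pm1$ and this proves the lemma. Assume that $p\geq5$.

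The inclusion $U\subset S^3$ extends to a $G$-equivariant open embedding $j:\tM\to S^3$. Indeed, $\tM$ is a tree of universal covers of punctured prime summands, glued along spheres. Each of these embeds in $S^3$, because the universal cover of a prime summand is $S^3$, $\R^3$, or $S^2\times\R$. We embed one of the $p$ branches attached to $U$ by placing each piece in the appropriate ball left empty by its predecessor, and we embed the other branches by equivariance. We obtain a map $J:=j\times j:\tC_2\to E_{a,b}$, and similarly a map $J':\tC_2'\to E_{a',b'}$.

A 2-cycle in a punctured 3-sphere is homologous to a combination of small spheres around the punctures. The difference between two coefficients is its intersection number with a path joining the two punctures. Hence, up to universal signs,
$$J_*S=\sum_{k\in G}\lambda_S(k)\,m_k\quad\text{for vertical $S$},\qquad J_*S=\sum_{k\in G}\lambda_S(-k)\,m_k\quad\text{for horizontal $S$}.$$
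The same formulas hold for $J'$, so \eqref{lambda} gives $J'_*\psi_*=J_*$.

Since $gU\cap U=\emptyset$ for $g\notin G$, the space $E_U$ is a subset of $\tC_2$, and $J$ restricts to the inclusion $E_U\subset E_{a,b}$. Thus the restriction of $J'\circ\psi$ to $E_U$ satisfies the hypotheses of Proposition \ref{rigidity}, with $\mu=1$ and $ab=a'b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only connected sums remain, and it is enough to find an orientation preserving homeomorphism for each matched pair $N,N'$. For lens spaces, this is Lemma \ref{lens-summand}. If $N$ is aspherical, Theorem \ref{geometrization} realizes the isomorphism of fundamental groups by a homeomorphism, which has degree $1$ because the fundamental class is preserved.

Finally, suppose that $K:=\pi_1N$ is finite and not cyclic. By Theorem \ref{geometrization}, $N'$ is homeomorphic to $N$. If the homeomorphism reversed orientation, we would obtain an automorphism $\theta$ of $K$ with $\theta_*[N]=-[N]$. We recall why this is impossible. By the classification of spherical space forms \cite{Scott}, $K$ is conjugate in $O(4)$ to an irreducible subgroup of $U(2)$, and it contains an element $g$ of order $4$. The eigenvalues of $g$ lie in $\{\pm\sqrt{-1}\}$, and they are equal exactly when $g$ is central. Thus the weights of $g$ and of $\theta(g)$ have the same product modulo $4$, and $\theta$ takes the fundamental class of $S^3/\langle g\rangle$ to that of $S^3/\langle\theta(g)\rangle$. Applying the transfer to the equation $\theta_*[N]=-[N]$ gives the opposite sign. This is a contradiction, since these classes have order $4$.
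\end{proof}

\subsection{Unordered configurations}

\begin{proof}[Proof of Corollary \ref{unordered}]
A homotopy equivalence identifies $W:=\pi^n\rtimes S_n$ with $(\pi')^n\rtimes S_n$. Let $B\subset W$ be the normal subgroup that corresponds to $(\pi')^n$. If $B=\pi^n$, then the equivalence lifts to the ordered configuration spaces, and Theorem \ref{main} applies.

Suppose that $n\geq3$ and $B\neq\pi^n$. The two subgroups have the same index, so the image of $B$ in $S_n$ is a nontrivial normal subgroup, and is therefore transitive. Taking commutators with $\pi^n$, we see that $B$ contains the kernel of the sum map from $\pi^n$ to the abelianization of $\pi$. The image of $\pi^n$ in $W/B\cong S_n$ is then central, and hence trivial. This forces $B=\pi^n$, a contradiction.

If $n=2$, we may assume that $\pi$ and $\pi'$ are nontrivial, and $W$ is a standard wreath product. By results of Neumann \cite[Theorems 9.12 and 10.1]{Neumann}, we have $\pi\cong\pi'$, and the subgroup $\pi^2$ is characteristic unless $\pi$ is a generalized dihedral group. The only such fundamental groups of closed orientable 3-manifolds are $\Z/2$ and $\Z/2*\Z/2$, and each of them determines the manifold.
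\end{proof}

\end{document}
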